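# The symplectic isotopy problem is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a closed symplectic $4$-manifold that contains a symplectic surface of self-intersection zero and genus at least two. We show that no algorithm decides whether a connected symplectic surface, in a suitable fixed homology class of $X$, is isotopic to a fixed one. If $X$ is a projective surface fibered in curves of genus at least two, no algorithm decides whether a symplectic surface in a suitable hyperplane class is isotopic to a complex curve. The results apply to $E(n)$ for $n\ge3$, to $\mathbb P^2$ blown up at $13$ or more points, and to a blow-up of every closed symplectic $4$-manifold.

## 1. Introduction and statement of the result

The symplectic isotopy problem asks for the classification, up to isotopy, of the connected symplectic surfaces in a homology class of a symplectic $4$-manifold. In a Kähler surface it asks in particular which of them are isotopic to complex curves (see [FS], [Au]). Siebert and Tian [ST] proved that all of them are, for degree at most $17$ in $\mathbb P^2$. On the other hand, Fintushel and Stern [FS] obtained infinitely many nonisotopic homologous tori by braiding parallel copies of an elliptic fiber. Etgü and Park [EP] and Vidussi [V] reached further classes, including the primitive fiber class of $E(n)$, $n\geq3$, in [V]. Examples of higher genus are due to Smith [Sm] and to Park, Poddar and Vidussi [PPV].

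These results show that the list of isotopy classes can be infinite. They leave open whether the classes can be told apart, or at least whether the class of the complex curves can be recognized. We prove that in general neither can be done.

Fix a finitely presented group $U$ with unsolvable word problem. Throughout, $w$ is a word in its generators.

**Theorem 1.1.** *Let $(X,\omega)$ be a closed connected symplectic $4$-manifold containing a connected symplectic surface $F$ with $F\cdot F=0$ and genus at least $2$. There are a connected symplectic surface $\Sigma_*$ and an effective construction of connected symplectic surfaces $\Sigma_w$, all homologous to $\Sigma_*$, such that:*

1. *if $w=1$ in $U$, then $\Sigma_w$ is symplectically isotopic to $\Sigma_*$;*
2. *if $w\ne1$ in $U$, then the pairs $(X,\Sigma_w)$ and $(X,\Sigma_*)$ are not homeomorphic.*

*Hence no algorithm decides whether a connected symplectic surface in this class is isotopic to $\Sigma_*$, whether isotopy is taken to be symplectic, smooth or topological.*

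**Theorem 1.2.** *Let $X$ be a smooth projective surface with a holomorphic map onto a curve whose general fiber is connected of genus at least $2$, and let $\omega$ be any Kähler form. Then $\Sigma_*$ can be taken to be a hyperplane section in a suitable projective embedding, and $\Sigma_w$ is isotopic to a complex curve if and only if $w=1$. Hence no algorithm decides whether a symplectic surface in $X$ is isotopic to a complex curve.*

The construction is effective in the following sense. The surface $\Sigma_w$ is obtained from one fixed surface by braiding parallel sheets along finitely many fixed annuli, as in [FS], and the braid words are computed from $w$. These words are the input of the decision problem.

Theorem 1.2 applies to the hypersurfaces of tridegree $(2,2,n)$ in $(\mathbb P^1)^3$ with $n\ge3$, which are elliptic surfaces $E(n)$. It also applies to the hypersurfaces of tridegree $(1,2,3)$, which are blow-ups of $\mathbb P^2$ at $13$ points, and to smooth surfaces of degree at least $5$ in $\mathbb P^3$ that contain a line. Blowing up points on a Donaldson surface shows that every closed symplectic $4$-manifold has a blow-up to which Theorem 1.1 applies.

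One more blow-up makes the class primitive and removes the topological difference between the surfaces.

**Corollary 1.3.** *For $X$ as in Theorem 1.1, symplectic isotopy is undecidable for a family of connected symplectic surfaces in a primitive class of $X\#\overline{\mathbb P}{}^2$. If $X$ is simply connected, these surfaces have simply connected complements and are all topologically isotopic.*

The closest undecidability result known to us is due to Liberman and Teicher [LT]. It concerns Hurwitz equivalence of braid factorizations with unrestricted factors, which need not describe surfaces. For unrecognizable smooth $4$-manifolds and nonorientable surfaces, see [DKLR] and its references.

Here is an outline of the proof. We smooth the union of a Donaldson surface $S$ and many parallel copies of $F$, and we braid the sheets over the handles of $F$. Moving a branch point around a handle is an isotopy, and it changes the braid carried by that handle. So if the braids on the other handles generate the whole braid group, this braid can be changed at will. We use Mihailova's fiber product [Mih] to choose braids that generate when $w=1$, and that otherwise preserve a homomorphism from the group of the complement onto a nonabelian group.

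The main difficulty is that smoothing the intersections with $S$ tends to identify all meridians. Lemma 2.4 prevents this, at the cost of a bounded number of handles. The bound does not depend on $S\cdot F$, because all but one of the sheets coming from $S$ are moved together as a single strand.

Our surfaces have large genus, and we say nothing about tori. The hypothesis on $F$ excludes $\mathbb P^2$, $E(1)$ and $E(2)$.

## 2. Construction of the family of braided surfaces

Nothing in this section depends on $X$.

Let $V\cong\mathbb C^{23}$ be the space of monic polynomials of degree $23$. Let $\mathcal D_0$ consist of those that vanish at $0$, and $\mathcal D_1$ of those with a multiple root. Both are irreducible hypersurfaces. Put $\mathcal D=\mathcal D_0\cup\mathcal D_1$. By adding a marked point at $0$ to the roots, we regard $V\setminus\mathcal D$ as the space of configurations of $24$ points of $\mathbb C$, one of them marked, up to translation.

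Put $\beta_e(b)=e+b/(1-eb)$. Then
$$\beta_e(b)-\beta_{e'}(b)=(e-e')\Big(1+\frac{b^2}{(1-eb)(1-e'b)}\Big).\tag{1}$$
For $|b|\le\frac12$ and small $e,e'$, the last factor is within $\frac13$ of $1$. Fix real numbers $0<q_1<\dots<q_{22}<\frac14$ and a very small $e_1<0$. Consider the map of the disk $B=\{|b|\le\frac12\}$ to $V$ given by
$$b\longmapsto(q_1,\dots,q_{22},\ \beta_{e_1}(b),\ b),\tag{2}$$
where the last point is the marked one. Let $\ell$ be its boundary loop, and let $*$ be its value at $b=\frac12$. The group $G=\pi_1(V\setminus\mathcal D,*)$ is the subgroup of the braid group $B_{24}$ generated by $\sigma_1,\dots,\sigma_{22}$ and $\tau=\sigma_{23}^2$.

**Definition 2.1.** Let $R$ be a compact connected oriented surface with one boundary circle. A smooth map $f:R\to V$ with boundary loop $\ell$ is *positive* if it meets $\mathcal D$ only at smooth points, transversely and positively. The points of $f^{-1}(\mathcal D)$ are its *special points*. Two positive maps are *equivalent*, written $f\sim f'$, if they are homotopic through positive maps. The *holonomy* of $f$ is the induced homomorphism $\pi_1(R\setminus f^{-1}\mathcal D)\to G$.

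The map (2) meets $\mathcal D_0$ transversely at $b=q_i$. It meets $\mathcal D_1$ with multiplicity two where $\beta_{e_1}(b)=q_i$. A small perturbation, holomorphic near these points, gives a positive map $f_*$. Every positive map meets both $\mathcal D_0$ and $\mathcal D_1$, since the intersection numbers depend only on $\ell$.

The holonomy of $f_*$ is onto. Indeed, bringing $b$ through the upper half plane to the immediate right of $q_i$ produces the half twist on the upper arc joining the $i$-th and the $23$rd points. These half twists generate $B_{23}$. The special point $b=q_{22}$ supplies a conjugate of $\tau$ by a power of $\sigma_{22}$.

A *collapse* $R\to B$ maps a collar of $\partial R$ diffeomorphically onto $B\setminus\{0\}$, respecting the parametrization of the boundary, and maps the rest of $R$ to $0$. A positive map is *standard* if it is equivalent to the composition of a collapse with $f_*$. By uniqueness of collars, all standard maps on $R$ are equivalent. Being standard is preserved by diffeomorphisms of $R$ that fix the boundary.

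Suppose that $f=*$ on an annulus $N=S^1\times[0,1]$ with connected complement. For $g\in G$, let $f^g$ be obtained by *inserting* $g$: we replace $f|_N$ by $(\theta,s)\mapsto g(s)$. A *lasso* is a loop that follows a path to a special point, circles that point once, and returns along the same path.

**Lemma 2.2.** *Let $K\subset G$ be generated by the holonomies of the lassos in $R\setminus\operatorname{int}N$ based at a point of $S^1\times\{0\}$. Then $f^{kg}\sim f^g$ for all $k\in K$ and $g\in G$. In particular, if the holonomy of $f$ on $R\setminus \operatorname{int}N$ is onto, then all the maps $f^g$ are equivalent.*

**Proof:** First we note that lassos with embedded paths generate $K$. Given an immersed path, take the double point that is visited last. Push the earlier branch along the final segment of the path and across the special point. This removes the double point. It conjugates the lasso by the lasso, or the inverse of the lasso, whose path takes the shortcut at that double point. Both new paths have fewer double points, so induction applies.

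Let $h$ be the holonomy of a lasso with embedded path. Let $c$ be a curve parallel and adjacent to $S^1\times\{0\}$, near which $f^g=*$. Let $d$ be a disk around the special point and most of the path. A neighborhood of $c$, $\partial d$ and the rest of the path is a pair of pants $P$, with boundary curves $c$, $\partial d$ and $c'$. After a homotopy away from the special points, $f^g|_P=h\circ u$. Here $u:P\to S^1$ is constant near $c$, and is an angular coordinate near each of the other two curves.

Adding one transverse turn to $u$ in a collar of each of the three curves does not change its homotopy class relative to $\partial P$. So inserting $h^{\pm1}$ along $c$ has the same effect as adding the opposite turns along $\partial d$ and $c'$. The latter operation is composition with Dehn twists about $\partial d$ and $c'$.

In $R$, the first twist is isotopic to the identity. The second is isotopic to a twist about $c$, which does not change $f^g$. Composition with an isotopy of $R$ is a homotopy through positive maps. Hence $f^{h^{\pm1}g}\sim f^g$.

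Finally, $K$ is normalized by the holonomy of $R\setminus\operatorname{int}N$. It contains meridians of both components of $\mathcal D$, and these normally generate $G$. This gives the last assertion. $\square$

Given a positive map $f$, make it equal to $*$ on a small disk near the base point. Take there the connected sum of $R$ with $r$ tori, each mapped to $*$, and insert $g_j$ along a nonseparating annulus of the $j$-th torus. We denote the result by $f\natural(g_1,\dots,g_r)$. If $f$ is standard, so is $f\natural(1,\dots,1)$.

The next proof adapts Livingston's bordism argument [Li]; see also [DT, §6].

**Proposition 2.3.** *For every positive map $f$ there is a finite list $\mathbf k$ of elements of $G$ such that $f\natural\mathbf k$ is standard.*

**Proof:** Let $W$ be a connected oriented cobordism from $R$ to $B$ that is a product along the boundary. Since $V$ is contractible, $f$ and $f_*$ extend to a map $W\to V$ given by $\ell$ on the side boundary. A generic extension misses the singular locus of $\mathcal D$, which has real codimension $4$, and is transverse to the rest of $\mathcal D$. By positivity, the preimage of $\mathcal D$ consists of circles and of arcs running from $R$ to $B$.

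We remove the circles by changing $W$. Take a point on a circle, and a point on an arc lying over the same $\mathcal D_i$. Join their images by a path in the smooth locus of $\mathcal D$, using irreducibility. We may assume that, on a ball $I\times D^2$ about each of the two points, the map is the projection to a normal disk of $\mathcal D_i$. Delete the balls and join their boundaries by $S^2\times[0,1]$, using the reflection of $I$. Map this tube to the normal disks along the path. The new cobordism is oriented, and the circle has been joined to the arc.

When only arcs remain, the complement of their tubular neighborhood is a connected cobordism between nonempty surfaces. It has a handle decomposition with $1$-handles followed by $2$-handles. So $W$ has a Morse function that is monotone on the arcs and whose middle level is obtained both from $R$ and from $B$ by adding tubes. The restriction of the map to each regular level is positive.

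Each tube is mapped, up to homotopy, through its core arc. Slide its feet to the base point, avoiding the special points. We find that $f\natural\mathbf k$ is equivalent to $f_*\natural\mathbf k'$ for some lists $\mathbf k,\mathbf k'$, up to a diffeomorphism fixing the boundary. The holonomy of $f_*$ is onto, so $f_*\natural\mathbf k'\sim f_*\natural(1,\dots,1)$ by Lemma 2.2. This map is standard. $\square$

We now introduce the groups. Let $Q$ be the Coxeter group generated by the five involutions in the list $L=(x,y_1,y_1',y_2,y_2')$, with the relations
$$(xy_i)^{11}=(xy_i')^{13}=1,\qquad i=1,2.$$
The exponents are odd, so the five generators are conjugate. Let $\Lambda$ be the free group on these five letters. Lemma 5.1 in the Appendix computes from $w$ a presentation $Q_w=\Lambda/\langle\!\langle r_1(w),\dots,r_a(w)\rangle\!\rangle$ of a quotient of $Q$, with $a$ independent of $w$, such that:

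- if $w=1$, the $r_j(w)$ normally generate the subgroup $\Lambda^+$ of words of even length;
- if $w\ne1$, the group $Q_w$ is nonabelian.

Let $\xi_1,\dots,\xi_{24}$ be the standard meridians of the configuration $*$, based far up in the upper half plane. A *coloring* is a homomorphism from the free group on the $\xi_i$ to a group, and the image of $\xi_i$ is the color of the $i$-th point. Braids act on colorings on the right, by Hurwitz moves. A *block* is a set of consecutive points whose colors have product $1$. We use three elementary rules.

**(a)** Carrying a block along a loop around the other points conjugates its colors by the value of that loop, and changes no other color. Two adjacent blocks can be exchanged with their colors unchanged.

**(b)** Given a point of a block, there is a pure braid on the block that conjugates all its colors by the color of that point. For the first point, move it over the others to the end of the block and then back under them. For any other point, first bring it to the front.

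**(c)** The half twist on the upper arc joining two points preserves every coloring in which these two points have the same color.

Let $\rho$ be the $Q$-coloring in which the points form twelve consecutive pairs, the two points of each pair have the same color, and the colors of the pairs are
$$(L,\ L,\ x,\ x).$$
Let $G_\rho\subset G$ be its stabilizer, and let $\rho_w$ be the induced $Q_w$-coloring.

A positive map is *compatible* with a coloring if two conditions hold. Its holonomy preserves the coloring. At each special point, the meridians of the two colliding points, taken in a small disk around the collision, have the same color.

The map $f_*$ is not compatible with $\rho$. The next lemma shows that a map of higher genus can be. Its manipulation of pairs goes back to Clebsch's classification of simple branched covers.

**Lemma 2.4.** *There is a positive map $f_0$ compatible with $\rho$.*

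**Proof:** Let $\Phi=\langle\xi_1,\dots,\xi_{22}\rangle$ and $\partial=\xi_1\cdots\xi_{22}$. For $u\in\Phi$, let $\Pi(u)\in G$ be the braid that translates the last pair of points along $u$. By (1), $\ell=\Pi(\partial)$.

If $\rho(u)=1$, then $\Pi(u)\in G_\rho$ by (a). This gives a homomorphism
$$\vartheta:\ker(\rho|_\Phi)\longrightarrow H_1(G_\rho;\mathbb Z),\qquad u\longmapsto[\Pi(u)].$$
Conjugation by $B_{22}$ acts on the braids $\Pi(u)$ through the usual action on $\Phi$. So $\vartheta$ is invariant under $B_{22}\cap G_\rho$.

Consider the bases of $\Phi$ obtained from $(\xi_1,\dots,\xi_{22})$ by Hurwitz moves. Call such a basis *rich* if its colors form eleven equal pairs, all with colors in $L$, and each entry of $L$ colors at least two pairs. Let $p$ be the product of the two elements of a pair in a rich basis. We claim that $\vartheta(p)$ depends only on the color $s$ of that pair.

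Move the pair to the front, keeping $p$ and all colors unchanged. The other ten pairs still display all five generators. Apply (a) to these ten pairs alone. We can arrange five of them to have colors $L$. These generate $Q$, so we can then conjugate the color of each of the other five to $x$. The colors of the pairs are now $(s,L,x,x,x,x,x)$. Two bases with the same colors differ by an element of $B_{22}\cap G_\rho$, which proves the claim. Write $\vartheta_s=\vartheta(p)$.

By (a), there is a rich basis with colors $(L,L,s')$ for every $s'\in L$. The product of the elements of any of our bases is $\partial$. Therefore
$$\vartheta(\partial)=2\sum_{s\in L}\vartheta_s+\vartheta_{s'}\qquad\text{for every }s'\in L.$$
So all the $\vartheta_s$ are equal, and $\vartheta(\partial)=11\,\vartheta(\xi_{21}\xi_{22})$. This means that
$$\ell=\Pi(\xi_{21}\xi_{22})^{11}\prod_{i=1}^{g_0}[u_i,v_i]\qquad\text{for some }u_i,v_i\in G_\rho.\tag{3}$$

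Now $\Pi(\xi_{22})=\sigma_{22}\tau\sigma_{22}$, and $\Pi(\xi_{21})$ is its conjugate by $\sigma_{21}^{\pm1}$. Thus $\Pi(\xi_{21}\xi_{22})$ is a product of six positive meridians of $\mathcal D$. They involve only the last four points, all of which have color $x$. Relation (3) defines a map from a surface of genus $g_0$, with $66$ disks removed, to $V\setminus\mathcal D$. Filling in the meridian disks gives $f_0$. $\square$

Let $A$ be the block formed by the first ten points, and $A'$ the block formed by the next ten. For $s\in L$, let $\iota(s)$ be the braid on $A$ given by (b) for the first point of the pair that $\rho$ colors $s$. Let $\kappa(s)$ carry $A$ rigidly around the corresponding point of $A'$.

These choices define homomorphisms $\iota,\kappa:\Lambda\to G$, whose images commute. Consider the colorings obtained from $\rho$ by conjugating the colors of $A$ by an element $g\in Q$. On these, $\iota(u)$ acts by $g\mapsto gu$, and $\kappa(u)$ acts by $g\mapsto u^{-1}g$. Consequently $\iota(s)\kappa(s)\in G_\rho$, and the braids
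$$\alpha_j(w)=\iota(r_j(w)),\qquad j=1,\dots,a,$$
preserve $\rho_w$.

**Lemma 2.5.** *There is a finite list $\boldsymbol\gamma$ of elements of $G_\rho$, independent of $w$, such that $\boldsymbol\gamma$ and the $\alpha_j(w)$ generate $G$ whenever $w=1$. The group generated by $\boldsymbol\gamma$ permutes the unmarked points transitively.*

**Proof:** We first show that the group $G'$ generated by $G_\rho$ and $\iota(\Lambda^+)$ is $G$. For $i\le20$, let $h_i$ be the half twist on the upper arc from the $i$-th point to the $21$st.

Let $i\le10$. There is $u\in\Lambda$ such that the $i$-th color of $\rho\cdot\iota(u)$ is $x$. Replacing $u$ by $xu$ if necessary, we may take $u\in\Lambda^+$. By (c), $\iota(u)h_i\iota(u)^{-1}\in G_\rho$, so $h_i\in G'$. The braid exchanging $A$ and $A'$ lies in $G_\rho$. Conjugating $\iota$ by it gives the same conclusion for $11\le i\le20$. The $h_i$ generate $B_{21}$, and $\sigma_{21},\sigma_{22},\tau$ lie in $G_\rho$. Hence $G'=G$.

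Since $G$ is finitely generated, it is generated by $\iota(\Lambda^+)$ and a finite list $\boldsymbol\gamma$ in $G_\rho$. The transitivity follows because the image of $\iota$ consists of pure braids.

Add the five elements $\iota(s)\kappa(s)$ to the list. Conjugation by $\iota(s)\kappa(s)$ sends $\iota(r)$ to $\iota(srs^{-1})$. So the group generated by $\boldsymbol\gamma$ and the $\alpha_j(w)$ contains the image under $\iota$ of the normal closure of the $r_j(w)$. For $w=1$ this image is $\iota(\Lambda^+)$. $\square$

Let $\boldsymbol\sigma=(\sigma_1,\dots,\sigma_{22},\tau)$. By Proposition 2.3 we can fix a list $\mathbf k$ such that $f_0\natural(\boldsymbol\gamma,\boldsymbol\sigma,\mathbf k)$ is standard. Let $\mathbf 1$ be a list of identity elements as long as $(\boldsymbol\sigma,\mathbf k)$, and define
$$f_w=f_0\natural\big(\boldsymbol\gamma,\ \mathbf 1,\ \alpha_1(w),\dots,\alpha_a(w)\big).$$
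The genus $g_1$ of its domain does not depend on $w$. On a surface of larger genus, define $f_w$ by appending more entries equal to $1$.

**Proposition 2.6.** *The map $f_w$ is compatible with $\rho_w$. If $w=1$, it is standard.*

**Proof:** Compatibility follows from Lemma 2.4, since all the inserted braids preserve $\rho_w$.

Let $w=1$. By Lemma 2.5, the handles carrying $\boldsymbol\gamma$ and the $\alpha_j(w)$ already have holonomy group $G$. By Lemma 2.2 we may change the entries of $\mathbf 1$, one at a time, into $(\boldsymbol\sigma,\mathbf k)$. Now the handles carrying $\boldsymbol\sigma$ have holonomy group $G$, so we may change each $\alpha_j(w)$ into $1$. The result is standard by the choice of $\mathbf k$. $\square$

## 3. Symplectic surfaces associated to $f_w$

We recall that the positive transverse double points of an immersed symplectic surface can be smoothed symplectically, with local model $z_1z_2=\epsilon$. The symplectic isotopy class of the result is constant in families of such immersions.

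**Lemma 3.1.** *There is a connected symplectic surface $S\subset X$ that meets $F$ transversely and positively in $n>0$ points, whose class is divisible by $2$, and whose meridian is central in $\pi_1(X\setminus S)$.*

**Proof:** Choose a rational symplectic form $\omega'$ near $\omega$. Choose an $\omega'$-compatible almost complex structure $J$, tamed by $\omega$, for which $F$ is holomorphic. Donaldson's theorem [Do] gives asymptotically $J$-holomorphic surfaces dual to large even multiples of an integral class proportional to $[\omega']$. They are $\omega$-symplectic. The defining sections can be taken uniformly transverse to zero along $F$ as well [CM, §8], which makes the intersections transverse and positive.

By the proof of the Lefschetz theorem in [Do, Proposition 39], $X$ is obtained from a tubular neighborhood of such a surface $S$ by attaching handles of index at least $2$. So $S$ is connected, and the fundamental group of its normal circle bundle surjects onto $\pi_1(X\setminus S)$. The meridian is central in the former group. $\square$

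In the situation of Theorem 1.2, we take for $F$ a smooth fiber and for $S$ a general member of $|2H|$, with $H$ very ample. The same conclusions hold, because $X\setminus S$ is affine.

Note that $n$ is even. After a symplectic isotopy of $S$ [Go, Lemma 2.3], the surface $F$ has a neighborhood $F\times D$, where $D=\{|z|\le1\}$, with a product form $\omega_F+\omega_D$, in which $S$ consists of $n$ vertical disks.

Choose $e_1<e_2<\dots<e_n=0$, with $|e_2|$ much smaller than $|e_1|$. Take an open disk $\Delta\subset F$ containing $S\cap F$. Take an orientation-preserving diffeomorphism $t:\Delta\to\mathbb C$ that sends these points to $e_1,\dots,e_n$. Holomorphic curves in the coordinates $(t,z)$ are symplectic.

Let $\Gamma\subset F\times\mathbb C$ be a properly immersed oriented surface with positive transverse double points. Suppose that:

- for large $|z|$, it consists of $n$ holomorphic graphs $t=e_j+O(1/z)$;
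- each tangent plane either projects to $F$ by an orientation-preserving isomorphism, or is vertical with the complex orientation.

Multiply the $z$-coordinate by a small $\lambda>0$. The result is symplectic. Indeed, the ends are holomorphic, and on the remaining compact part $\omega_F\ge0$, with $\omega_D>0$ near the zeros of $\omega_F$.

In the region $\frac12\le|z|\le1$, the rescaled ends are $C^1$-close to the vertical disks, so we can cut them off and join them to the rest of $S$. Smoothing the double points gives a symplectic surface $\Sigma(\Gamma)\subset X$. One value of $\lambda$ serves for a compact family of surfaces $\Gamma$. So a path of such surfaces gives a symplectic isotopy for the fixed form $\omega$, supported in $F\times D$.

Let $\Delta_0=\{|t|\le2\}$ and $F^\circ=F\setminus\operatorname{int}\Delta_0$. Let $b:F^\circ\to B$ be a collapse that equals $1/t$ on a very large annulus $2\le|t|\le T$ and vanishes outside a compact subset of $\Delta$.

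Given $p\geq1$ numbers $0<q_1<\dots<q_p<\frac14$, consider the $p$ lines and $n$ hyperbolas
$$\prod_{i=1}^p(z-q_i)\ \prod_{j=1}^n\big((z-e_j)(t-e_j)-1\big)=0.\tag{4}$$
The $j$-th hyperbola is $z=\beta_{e_j}(1/t)$. Let $\Gamma_p$ be given by (4) over $\Delta_0$, and by the graphs $z=q_i$ and $z=\beta_{e_j}(b)$ over $F^\circ$.

By (1), two hyperbolas meet only near $t=\pm\sqrt{-1}$, hence over $\Delta_0$. Over $\Delta_0$ the hyperbolas avoid the tube $|z|\le\frac14$, which contains the lines. Outside $\Delta$, all the sheets are horizontal.

Let $\Sigma_m(F)$ be the smoothing of the union of $S$ and $m$ parallel copies of $F$.

**Lemma 3.2.** *Let $m=p+n$. The surface $\Sigma(\Gamma_p)$ is symplectically isotopic to $\Sigma_m(F)$. Moreover, inserting any element of $B_m$ along a nonseparating annulus in $F\setminus\Delta$ does not change the symplectic isotopy class of $\Sigma_m(F)$.*

**Proof:** Let $z_1,\dots,z_m$ be the numbers $q_i$ and $e_j$. Consider the polynomials
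$$\prod_{i=1}^m(z-z_i)\prod_{j=1}^n(t-e_j)+P(t,z),\qquad\deg_tP<n,\quad\deg_zP<m.$$
Their zero sets have $m$ ends $z=z_i+O(1/t)$, which we cut off to be horizontal, and $n$ ends $t=e_j+O(1/z)$. The smooth members form a nonempty Zariski open subset of an affine space, which is connected. Both (4) and the member $P=0$ are nodal, and nearby smooth members are their smoothings. This proves the first assertion. The deformation is constant outside $\Delta$, so it can also be performed after a braid has been inserted there.

Over $F^\circ$, the smoothing of $\Gamma_p$ is the set of roots of a family of monic polynomials of degree $m$, and this family meets the discriminant transversely and positively. As for $f_*$, its lassos inside $\Delta$ give the half twists joining each $q_i$ to the first hyperbola. The passage of the hyperbolas across $q_p$ gives $\sigma_p,\dots,\sigma_{m-1}$. These elements generate $B_m$. The proof of Lemma 2.2 applies with the discriminant in place of $\mathcal D$, and it removes the inserted braid. $\square$

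Now take $p=22$, and let $f:F^\circ\to V$ be positive. We may assume that $f=f_*\circ b$ on a collar. Let $\Gamma_f$ agree with $\Gamma_{22}$ over $\Delta_0$. Over $F^\circ$, let it be the union of the surface
$$\{(v,z):\ z-b(v)\text{ is a root of }f(v)\}\tag{5}$$
and the $n-1$ graphs
$$z=b+\nu\cdot\big(\beta_{e_j}(b)-b\big),\qquad2\le j\le n.\tag{6}$$
Here $\nu:F^\circ\to(0,1]$ equals $1$ near the boundary and equals a small constant outside the collar. Thus the marked strand is replaced by a thin cable of $n-1$ strands.

Near a special point over $\mathcal D_1$, the two colliding sheets of (5) have an equation $(z-\phi(v))^2=\psi(v)$, where $\psi$ is an oriented local coordinate. So (5) is smooth there, with a positively oriented vertical tangent plane. Near a special point over $\mathcal D_0$, one sheet of (5) meets each graph (6) once, transversely and positively.

Hence $\Sigma(f)=\Sigma(\Gamma_f)$ is defined, and its symplectic isotopy class depends only on the equivalence class of $f$. Its homology class is $[S]+(n+22)[F]$.

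**Definition 3.3.** If $F$ has genus at least $g_1$, put $\Sigma_w=\Sigma(f_w)$ and $\Sigma_*=\Sigma_{n+22}(F)$.

**Proposition 3.4.** *The surface $\Sigma_w$ is connected. If $w=1$, it is symplectically isotopic to $\Sigma_*$ by an isotopy supported in $F\times D$.*

**Proof:** The graphs (6) and one sheet of (5) are joined to $S$ through the hyperbolas. The sheets of (5) are permuted transitively, by Lemma 2.5. So $\Sigma_w$ is connected.

If $w=1$, then $f_w\sim f_*\circ b$ by Proposition 2.6. The surface $\Gamma_{f_*\circ b}$ is $\Gamma_{22}$ with the cable made thinner and some double points already smoothed. So Lemma 3.2 applies. $\square$

## 4. Undecidability of isotopy

For a connected surface $\Sigma\subset X$ with meridian $\mu$, put
$$\pi(\Sigma)=\pi_1(X\setminus\Sigma)/\langle\!\langle\mu^2\rangle\!\rangle.$$
Whether $\mu$ is central in $\pi(\Sigma)$ depends only on the homeomorphism type of $(X,\Sigma)$.

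We first specify the choice of $\Delta$. Since $[S]$ is divisible by $2$, there is a homomorphism $\chi:\pi_1(X\setminus S)\to\mathbb Z/2$ that is nonzero on the meridian. Its restriction to $F\setminus S$ is dual to an embedded $1$-manifold with boundary $S\cap F$. Band sums remove the closed components, leaving disjoint arcs. We take $\Delta$ and $t$ so that $\Delta_0$ contains these arcs. Then $\chi$ is trivial on $\pi_1(F^\circ)$.

**Proposition 4.1.** *The meridian is central in $\pi(\Sigma_*)$. If $w\ne1$, it is not central in $\pi(\Sigma_w)$.*

**Proof:** Put $m=n+22$, which is even. Before smoothing, the complement of the union of $S$ and the parallel copies in $F\times D$ is $(F\setminus S)\times(D\setminus m\text{ points})$. Smoothing a double point identifies the meridians of its two branches. So each horizontal meridian becomes equal to the meridian $\mu$ of a chosen vertical disk.

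It follows that $\pi_1(X\setminus\Sigma_*)$ is generated by the image of $\pi_1(X\setminus(S\cup (F\times D)))$, and that the loop $\partial D$ represents $\mu^m$. This loop is trivial in $\pi(\Sigma_*)$. Therefore $\pi(\Sigma_*)$ is a quotient of $\pi_1(X\setminus S)$, in which $\mu$ is central by Lemma 3.1.

For the second assertion, we construct a homomorphism $\pi_1(X\setminus\Sigma_w)\to Q_w$ on three pieces.

*Over $F^\circ$.* Away from the special points, the complement of $\Gamma_{f_w}$ is a bundle of punctured disks. Color the fiber by $\rho_w$, giving each strand of the cable the color of the marked point. This is consistent, since that color is an involution and $n-1$ is odd. The holonomy preserves this coloring. So it extends to a homomorphism on the bundle that is trivial on $F^\circ\times\partial D$. Filling in the fibers near the special points, and smoothing, imposes only the equality of the meridians of colliding strands. These equalities hold by compatibility.

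*Over $\Delta_0$.* On the complement of the hyperbolas, take the linking number modulo $2$, with values in $\langle x\rangle$. It is trivial on the tube $\Delta_0\times\{|z|\le\frac14\}$, described before rescaling. Inside this tube, replace it by the coloring of the $22$ lines given by $\rho_w$. This is possible because these colors have product $1$. The homomorphism respects the smoothing of the double points between hyperbolas. Over $\partial\Delta_0$ it agrees with the first one: they coincide on the fiber, and both are trivial on $\partial\Delta_0\times\partial D$ because $n$ is even.

*Outside $F\times D$.* On $(F\setminus S)\times\partial D$, the homomorphism constructed so far takes values in $\langle x\rangle$. It is nontrivial around each point of $S\cap F$, and trivial on $F^\circ$ and on $\partial D$. So it agrees with $\chi$, and we extend it by $\chi$.

The resulting homomorphism is onto, and it sends a meridian to the involution $x$. Hence it factors through $\pi(\Sigma_w)$. If $w\ne1$, the group $Q_w$ is nonabelian and is generated by conjugates of $x$. So $x$ is not central. $\square$

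**Proof of Theorem 1.1:** Suppose that $F$ has genus at least $g_1$. Then (1) and (2) follow from Propositions 3.4 and 4.1. All choices were made independently of $w$, except for the braids $\alpha_j(w)$, and these are computed from $w$.

In general, let $F$ have genus $g\ge2$. Take $d$ parallel copies of $F$ in $F\times D$. Along a nonseparating annulus in $F\setminus\Delta$, insert a braid that permutes them cyclically. This gives a connected symplectic surface $F'$ of self-intersection $0$ and genus $d(g-1)+1$. It meets $S$ transversely and positively. For large $d$, its genus is at least $g_1$, and we apply the construction to $F'$ and $S$. $\square$

**Proof of Theorem 1.2:** Frame $F$ by the fibration, and frame $F'$ by the $D$-direction. We have $\Sigma_*=\Sigma_m(F')$, where $m=S\cdot F'+22$. The $m$ parallel copies of $F'$ are $md$ parallel copies of $F$ with one braid inserted. By Lemma 3.2, $\Sigma_*$ is symplectically isotopic to $\Sigma_{md}(F)$, that is, to the smoothing of the union of $S$ and $md$ smooth fibers near $F$.

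For large $d$, the sum of these fibers moves in a base point free linear system. So this nodal curve is very ample. Nearby smooth members of its linear system are smoothings of it, and we replace $\Sigma_*$ by one of them. For $w=1$, the surface $\Sigma_w$ is symplectically isotopic to this hyperplane section.

Conversely, a smooth complex curve that is topologically isotopic to $\Sigma_w$ is homologous to $\Sigma_*$, so it is ample. Its complement is affine, so its meridian is central, as in Lemma 3.1. By Proposition 4.1, $w=1$. $\square$

**Proof of Corollary 1.3:** Blow up a small ball centered on $S$ outside $F\times D$, with exceptional sphere $E$. The proper transforms $\tilde\Sigma_w$ and $\tilde\Sigma_*$ meet $E$ once, so their class is primitive. If $X$ is simply connected, so are their complements, and the surfaces are topologically isotopic by [Bo], [Su]. For $w=1$, the isotopy of Proposition 3.4 lifts to the blow-up.

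Conversely, suppose that $\tilde\Sigma_w$ is symplectically isotopic to $\tilde\Sigma_*$. Then a Hamiltonian diffeomorphism $\varphi$ carries the first surface to the second. Choose tame almost complex structures $J_0$ and $J_1$ for which $\tilde\Sigma_*\cup E$ and $\tilde\Sigma_*\cup\varphi(E)$, respectively, are holomorphic. Join them by a path $J_s$ that keeps $\tilde\Sigma_*$ holomorphic. Embedded exceptional spheres are automatically regular, so we may perturb the whole path, with its endpoints, to be generic subject to this condition.

Since $\tilde\Sigma_*$ has positive genus, it contains no nonconstant holomorphic sphere. So the usual transversality theorem [MS, Chapter 3] applies to all simple spheres, and every nonconstant $J_s$-holomorphic sphere has $c_1\ge1$. As $c_1(E)=1$, there is no bubbling in the class $[E]$. We obtain an isotopy of embedded spheres from $E$ to $\varphi(E)$. By positivity of intersections, each of them meets $\tilde\Sigma_*$ once and transversely.

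Hence the complements of $\tilde\Sigma_w\cup E$ and $\tilde\Sigma_*\cup E$ are diffeomorphic, by a map that preserves meridians. These complements are $X\setminus\Sigma_w$ and $X\setminus\Sigma_*$. By Proposition 4.1, $w=1$. $\square$

## 5. Appendix

It remains to construct the groups $Q_w$ used in Section 2. We rely on two classical results.

The first is the Adian–Rabin construction, in the form of [Mil, Lemma 3.6]. From $w$ one can compute a presentation of a group $H_w$ on two generators $a_1,a_2$, with a number of relators independent of $w$. The group $H_w$ is trivial if $w=1$, and contains $U$ if $w\ne1$.

The second is [LS, Chapter V, §9]. If a symmetrized set of relators in a free product satisfies $C'(1/6)$, then the factors embed in the quotient.

**Lemma 5.1.** *Let $Q_w$ be presented by the relators of $Q$ together with those of $H_w$, in which $a_i$ is replaced by $y_iy_i'$. If $w=1$, these relators normally generate $\Lambda^+$ in $\Lambda$. If $w\ne1$, then $Q_w$ contains $U$, and in particular it is nonabelian.*

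**Proof:** Let $w=1$. Then $y_iy_i'=1$ in $Q_w$, so $y_i=y_i'$. Hence $(xy_i)^{11}=(xy_i)^{13}=1$, which gives $y_i=x$. All relators have even length, so $Q_w=\Lambda/\Lambda^+$.

Let $w\ne1$. Then $H_w$ is not cyclic, so $a_1$ and $a_2$ are nontrivial. Let $D_i$ be the finite or infinite dihedral group with rotation subgroup $\langle a_i\rangle$, generated by reflections $y_i,y_i'$ with $y_iy_i'=a_i$. The amalgam
$$M=D_1*_{\langle a_1\rangle}H_w*_{\langle a_2\rangle}D_2$$
contains $H_w$, and $y_1,y_1',y_2,y_2'$ are four distinct involutions in it. The group $Q_w$ is the quotient of $M*\langle x\mid x^2\rangle$ by the four relators $(xy_i)^{11}$ and $(xy_i')^{13}$.

These relators have at least $22$ syllables. A subword $xyx$ determines the relator in which it occurs. So a piece of the symmetrized set has at most $3$ syllables. Since $3<22/6$, the condition $C'(1/6)$ holds, and $M$ embeds in $Q_w$. Finally, $U$ is nonabelian, because its word problem is unsolvable. $\square$
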